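\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[A square and two cubes]{Units modulo pairs of primes and the problem of a square and two cubes.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that every positive integer is of the form $x^2+y^3+z^3$ with $x,y,z\in\Z$. The same holds for every negative integer, except possibly the numbers $-6m^2$ with $(m,6)=1$. This answers a question of Jagy and Kaplansky outside one square class. It follows that every integer, without exception, is of the form $\pm x^2+y^3+z^3$.
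\end{abstract}

\maketitle

\section{Introduction.}
Let $n$ be an integer, and consider the equation
\begin{equation}\label{main}
x^2+y^3+z^3=n
\end{equation}
in integers of either sign. If we pair the two cubes, as Linnik \cite{L} and Watson \cite{Wa} do for sums of seven cubes, and put $A=y+z$, $w=y-z$ and $X=2x$, it becomes
\begin{equation}\label{conic}
X^2+3Aw^2=4n-A^3 .
\end{equation}
For fixed negative $A$ this is an equation of Pell type. To solve it one needs an ideal of norm $4n-A^3$ in $\Q(\sqrt{-3A})$, and this ideal has to be principal. We take for $A$ a quadratic polynomial in a variable $t$, depending on a rational parameter $\rho$, for which an identity supplies the ideal. The question of its class then leads to a second equation,
\begin{equation}\label{pell}
(eU)^2-ne\,(3\lambda t)^2=3eg\,(\lambda^2-e),
\end{equation}
where $e=n+2\rho^3$ and $g=\rho(\rho^3-4n)$. Here the field $K=\Q(\sqrt{ne})$ stays fixed as $\lambda$ varies, and the right side is only quadratic in $\lambda$.

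We choose $\lambda$ proportional to a quotient $q/p$ of two large primes, and a half-dimensional sieve makes \eqref{pell} soluble. The corresponding solution of \eqref{main} has $p$ and $q$ in its denominator. They can be removed by a unit of $K$, provided that this unit is nearly a primitive root modulo both primes. For a single field, primes with this property are provided by the Generalized Riemann Hypothesis \cite{CKY}. We avoid that hypothesis by preparing many values of $\rho$ and showing that one of them succeeds. In this way we obtain:

\begin{theorem}\label{thm1}
Let $n$ be an integer which is not of the form $-6m^2$ with $(m,6)=1$. Then $n=x^2+y^3+z^3$ for some integers $x,y,z$. In particular this holds for every positive integer.
\end{theorem}

If the square may also carry a sign, as in the easier Waring problem, no exception is left.

\begin{theorem}\label{thm2}
Every integer is of the form $\pm x^2+y^3+z^3$ with $x,y,z\in\Z$.
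\end{theorem}

In $1937$, Davenport and Heilbronn \cite{DH} showed that almost all positive integers are sums of a square and two positive cubes. In $1995$, Elkies and Kaplansky \cite{EK} used polynomial identities to write every integer as a sum of two squares and a cube. Jagy and Kaplansky \cite{JK} then proposed \eqref{main} as the next case, and checked it for $-4\cdot10^6\le n\le2\cdot10^6$. Identities dispose of some arithmetic progressions (see Lemma \ref{easy}), as they do for sums of four cubes \cite{De}, but we know of no earlier treatment of all positive $n$. Theorem \ref{thm1} falls short of a complete answer to their question, since we do not decide it for $n=-6m^2$ with $(m,6)=1$. The reason is given at the end of section \ref{badprimes}.

Choosing a fibre of a conic bundle by means of prime numbers is a method of Colliot-Th\'el\`ene and Sansuc \cite{CS}. It has been adapted to integral points on other surfaces by Gundlach \cite{Gu} and Mitankin \cite{Mi}, under Schinzel's hypothesis, and by Harpaz \cite{Ha}. Our use of id\`eles in section \ref{finish} is in the manner of \cite{CX}. The treatment of primitive roots is that of Gupta and Murty \cite{GM} and Heath-Brown \cite{HB}, applied to units by Narkiewicz \cite{Na}. Keeping several auxiliary choices, so that one of them is not exceptional, is also a device in the seven cubes problem \cite{Ka}. The sieve argument follows the pattern of Iwaniec \cite{Iw1}, and two sieves are combined as in \cite{BF}.

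Throughout, $\ell$ is a prime, $(\cdot/\ell)$ is the Legendre symbol, $(\cdot,\cdot)_\ell$ is the Hilbert symbol, and $\omega(k)$ is the number of prime factors of $k$.

\section{Preliminary lemmas.}

\subsection{Sieve estimates.}
Let $h$ be a multiplicative function on the squarefree integers with $0\le h(\ell)<1$, and let $V(z)=\prod_{\ell<z}(1-h(\ell))$. Let $D\ge z\ge2$ and $s=\log D/\log z$. \emph{Sieve weights of level $D$} are real numbers $\alpha_k^{\pm}$ with $|\alpha_k^\pm|\le1$, supported on the divisors $k\le D$ of $\prod_{\ell<z}\ell$, such that
\[
\sum_{k\mid m}\alpha_k^-\le\mathbf 1_{m=1}\le\sum_{k\mid m}\alpha_k^+
\]
for every divisor $m$ of that product.

\begin{lemma}\label{sieve}
\textup{(i)} If $h(\ell)=0$ for $\ell\le5$ and $h(\ell)\le6/\ell$ for all $\ell$, there are sieve weights with
\[
\sum_k\alpha_k^\pm h(k)=V(z)\bigl(1+O(\exp(-s))\bigr),
\]
where the implied constant is absolute.

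\textup{(ii)} Suppose that $V(u)/V(v)\le(\log v/\log u)^{1/2}(1+C/\log u)$ for $2\le u<v$, and that $1\le s\le2$. Then there are sieve weights with
\[
\sum_k\beta_k^-h(k)\ge V(z)\bigl(c_0\sqrt{s-1}-o(1)\bigr),\qquad
\sum_k\beta_k^+h(k)\le V(z)\bigl(C_0+o(1)\bigr).
\]
Here $c_0,C_0>0$ are absolute, and $o(1)$ refers to $D\to\infty$ with $C$ fixed.
\end{lemma}
\begin{proof}
Part (i) is the fundamental lemma (Lemma $6.3$ of \cite{IK}). Part (ii) is the half-dimensional sieve (see \cite{Iw2}, or Chapters $11$ and $14$ of \cite{FI}).
\end{proof}

We shall also use the Bombieri--Vinogradov theorem and the large sieve inequality
\begin{equation}\label{large}
\sum_{c\le C}\ \sideset{}{^*}\sum_{\chi\bmod c}\Bigl|\sum_{T<m\le2T}a_m\chi(m)\Bigr|^2\ll(C^2+T)\sum|a_m|^2,
\end{equation}
where the star restricts the sum to primitive characters (Theorems $17.1$ and $7.13$ of \cite{IK}).

\subsection{Units modulo primes.}
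Let $K_1,\dots,K_L$ be real quadratic fields whose compositum has degree $2^L$. Let $\ep_i\ne\pm1$ be a unit of norm $1$ in $K_i$, and let $0<\delta<1$. Consider the primes $p\in(T,2T]$ which split in every $K_i$. We call $p$ \emph{exceptional for $\ep_i$} if, for some prime $\ell\ge T^\delta$ dividing $p-1$, the unit $\ep_i$ is an $\ell$-th power modulo a prime ideal above $p$. As $\overline{\ep}_i=\ep_i^{-1}$, the choice of this ideal does not matter.

\begin{lemma}\label{artin}
Apart from $O(T^{1-\delta/2})$ primes, each $p$ is exceptional for at most $6\delta^{-2}$ of the $\ep_i$. The implied constant depends on $\delta$ and on the units.
\end{lemma}
\begin{proof}
We follow \cite{GM}. Put $R=\lceil2/\delta\rceil$ and $M=2T^{1-\delta}$. Suppose that $p$ is exceptional for more than $6\delta^{-2}$ of the units. Since $p-1$ has at most $2/\delta$ prime factors $\ell\ge T^\delta$, the same $\ell$ occurs for $R$ of them. Modulo a prime of the compositum above $p$, these $R$ units lie in a subgroup of $\F_p^*$ of order at most $M$. By the box principle, $p$ divides the norm of a number $\prod\ep_i^{k_i}-1$, where the product is over these $R$ units and $0<\max|k_i|\le M^{1/R}$. The units are multiplicatively independent, so this norm is not zero. There are $O(M)$ such norms, each with $O(M^{1/R})$ prime factors, and $M^{1+1/R}\ll T^{1-\delta/2}$.
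\end{proof}

\subsection{Polynomial identities.}
\begin{lemma}\label{easy}
Equation \eqref{main} is soluble if $n$ is a square, a multiple of $9$, or twice a square. If it is soluble for $n$, it is soluble for $64n$.
\end{lemma}
\begin{proof}
Squares are trivial, and
\begin{gather*}
(3k+3)^2+(k-1)^3+(-k-2)^3=9k,\\
(4k^3-6k^2+6k+1)^2+(4k-2k^2)^3+(1-2k^2)^3=2(3k+1)^2.
\end{gather*}
The second identity covers $2m^2$ when $3\nmid m$, and the first covers it when $3\mid m$. For the last assertion, replace $(x,y,z)$ by $(8x,4y,4z)$.
\end{proof}

From now on $n\ne0$. For a parameter $\rho$ we write
\begin{equation}\label{deg}
d=-3n,\qquad e=n+2\rho^3,\qquad g=\rho(\rho^3-4n),
\end{equation}
and we always suppose that $eg\ne0$. We set
\begin{equation}\label{At}
A=\frac{dt^2-g}{e},\qquad\pi_0=6nt(A-\rho),\qquad\pi_1=(\rho^3+2n)A-6n\rho .
\end{equation}

\begin{lemma}\label{identity}
We have $\pi_0^2+3A\pi_1^2=-3\rho^2g\,(4n-A^3)$.
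\end{lemma}
\begin{proof}
As polynomials in $A$,
\[
4n(eA+g)(A-\rho)^2-A\pi_1^2=\rho^2g\,(4n-A^3).
\]
Indeed the constant terms agree, and on the left the coefficients of $A^3$, $A^2$ and $A$ are
\begin{gather*}
4ne-(\rho^3+2n)^2=-\rho^2g,\qquad 4n(g-2\rho e)+12n\rho(\rho^3+2n)=0,\\
4n(\rho^2e-2\rho g)-36n^2\rho^2=0 .
\end{gather*}
We multiply by $-3$ and substitute $eA+g=-3nt^2$.
\end{proof}

\subsection{Local solutions.}
We define non-empty open sets $\cA_\ell\subset\Z_\ell$. Let $\cA_2=1+2\Z_2$ and $\cA_3=n-1+3\Z_3$. For $\ell\ge5$, let $\cA_\ell$ be the set of units $A$ such that $4n-A^3$ is a unit or $-3A$ is a square.

\begin{lemma}\label{local}
If $A\in\cA_\ell$, then \eqref{main} has a solution in $\Z_\ell$ with $y+z=A$.
\end{lemma}
\begin{proof}
For odd $\ell$ it is enough to solve \eqref{conic} in $\Z_\ell$. If $\ell\ge5$, the unimodular form $X^2+3Aw^2$ represents every unit, and it represents all of $\Z_\ell$ when $-3A$ is a square. If $\ell=3$, then $4n-A^3\equiv1\pmod3$ and we take $w=0$. If $\ell=2$, we choose $x$ with $n-x^2$ odd. Then $(4(n-x^2)-A^3)/(3A)\equiv1\pmod8$, so this number is the square of an odd $w$.
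\end{proof}

We say that $\rho\in\Q_\ell$ is \emph{admissible at $\ell$} if $(dt^2-g)/e\in\cA_\ell$ for some $t\in\Q_\ell$. This is an open condition on $\rho$.

\section{Main lemma.}
Let $W$ be a positive multiple of $30$, and let $a,b$ be integers prime to $W$. Let $E$ and $\Delta$ be rational numbers which are units at all primes not dividing $W$, and suppose that none of $E$, $\Delta$, $E\Delta$ is a square. We put $f(u,v)=v^2-Eu^2$. In this section $\ell$ never divides $W$, and we call it \emph{inert} if $(\Delta/\ell)=-1$. We assume that, for all large primes $p\equiv a$ and $q\equiv b\pmod W$,
\begin{equation}\label{parity}
(\Delta/p)=(\Delta/q)=1\qquad\text{and}\qquad\sum_{\ell\text{ inert}}\ord_\ell f(p,q)\ \text{ is even.}
\end{equation}
Let $\cP$ be the set of primes $p\in(T,2T]$ such that $p\equiv a\pmod W$ and no $\ell<T^\delta$ divides $p-1$. Define $\cQ$ in the same way with $b$ in place of $a$, and put
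\[
Z=\frac{T}{\phi(W)\log T}\prod_{\ell<T^\delta}\Bigl(1-\frac1\ell\Bigr).
\]

\begin{lemma}\label{mainlem}
There are positive absolute constants $\delta<1$, $c_1$, $C_1$ such that the following holds when $T$ is large in terms of $W,E,\Delta$. We have $|\cP|+|\cQ|\le C_1Z$. Moreover, if $\mathcal E$ is any set of at most $c_1Z$ primes, there are distinct $p\in\cP\setminus\mathcal E$ and $q\in\cQ\setminus\mathcal E$ such that $f(p,q)$ has no inert prime factor and $(p-1,q-1)$ has no prime factor $\ge T^\delta$.
\end{lemma}

It is essential that $\delta,c_1,C_1$ do not depend on $W,E,\Delta$. Let $\cL^{\pm}$ be the set of $\ell$ with $(E/\ell)=1$ and $(\Delta/\ell)=\pm1$. By Mertens' theorem in progressions,
\begin{equation}\label{mertens}
\sum_{\ell<v,\ \ell\in\cL^\pm}\frac1\ell=\frac14\log\log v+C^\pm+O_{W,E,\Delta}\Bigl(\frac1{\log v}\Bigr).
\end{equation}
An inert prime factor of $f(p,q)$ differs from $p$, so it belongs to $\cL^-$. Let $0<\gamma\le1/100$, and put
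\[
\delta=\gamma^2,\qquad\Pi=\prod_{\ell<T,\ \ell\in\cL^-}\Bigl(1-\frac2\ell\Bigr).
\]
We introduce three counts of pairs $(p,q)\in\cP\times\cQ$:
\begin{itemize}
\item $\Sigma_1$ counts those for which $f(p,q)$ has no inert prime factor below $T^{1-3\gamma}$;
\item $\Sigma_2$ counts those in $\Sigma_1$ for which $f(p,q)$ has some inert prime factor;
\item $\Sigma_3$ counts those for which $f(p,q)$ has no inert prime factor, and $p$ or $q$ is in $\mathcal E$.
\end{itemize}
There are $O(T^{2-\delta})$ pairs for which $p=q$, or for which $(p-1,q-1)$ has a prime factor $\ge T^\delta$. So the number of pairs that we seek is at least
\begin{equation}\label{total}
\Sigma_1-\Sigma_2-\Sigma_3-O(T^{2-\delta}).
\end{equation}
In sections \ref{S1} to \ref{S3} we prove that, if $\gamma$ is small enough and $T$ is large in terms of $\gamma,W,E,\Delta$, then
\begin{equation}\label{three}
\Sigma_1\gg\sqrt\gamma\,Z^2\Pi,\qquad\Sigma_2\ll\gamma\,Z^2\Pi,\qquad\Sigma_3\ll\sqrt{c_1}\,Z^2\Pi,
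\end{equation}
and $|\cP|+|\cQ|\ll Z$, all with absolute constants. Since $Z^2\Pi\ge T^2(\log T)^{-5}$ for large $T$, the lemma follows from \eqref{total} on fixing first $\gamma$ and then $c_1$.

\subsection{Study of the remainder terms.}
For $\ell<T^\delta$, let $\Omega_\ell$ be the set of $(u,v)\in\F_\ell^*\times\F_\ell^*$ such that either $(u-1)(v-1)=0$, or $\ell\in\cL^-$ and $f(u,v)=0$. Its density satisfies
\[
h_0(\ell)=\frac{|\Omega_\ell|}{(\ell-1)^2}=\frac{2+2\cdot\mathbf 1_{\ell\in\cL^-}}{\ell}+O\Bigl(\frac1{\ell^2}\Bigr),\qquad h_0(\ell)\le\frac4{\ell-1}.
\]
Let $k$ run over the squarefree products of such primes, and define $\Omega_k$ and $h_0(k)$ multiplicatively. Let $m$ run over the squarefree products of primes $\ell\ge T^\delta$ in $\cL^-$, and put $h_1(m)=2^{\omega(m)}/\phi(m)$. We denote by $N(k,m)$ the number of pairs of primes $p,q\in(T,2T]$ with $(p,q)\equiv(a,b)\pmod W$, $(p,q)\in\Omega_k$ and $m\mid f(p,q)$. With $Y=\phi(W)^{-1}\int_T^{2T}du/\log u$, we claim that
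\begin{equation}\label{level}
\sum_{k\le T^\gamma}\ \sum_{m\le T^{1-2\gamma}}\bigl|N(k,m)-Y^2h_0(k)h_1(m)\bigr|\ll\frac{T^2}{(\log T)^{10}}.
\end{equation}
In this subsection the implied constants may depend on $\gamma$ and $W$.

Let $P_u(\chi)$ be the sum of $\chi(p)$ over the primes $p\in(T,2T]$ with $p\equiv a\pmod W$ and $p\equiv u\pmod k$. Define $Q_v(\chi)$ likewise with $b$ and $v$. Then
\[
N(k,m)=\frac1{\phi(m)}\sum_{\nu^2\equiv E\bmod m}\ \sum_{(u,v)\in\Omega_k}\ \sum_{\chi\bmod m}\chi(\nu)P_u(\chi)Q_v(\overline\chi).
\]
As $p,q>m$, we may replace $\chi$ by the primitive character which induces it. Let $c$ be its conductor. Since $m$ has no prime factor below $T^\delta$, we have $\sum_{m\le T,\ c\mid m}h_1(m)\ll1/c$. Also $|\Omega_k|\le4^{\omega(k)}k$.

For $j\le T$ prime to $W$, let $R(j)$ be the largest difference, in absolute value, between $Y/\phi(j)$ and the number of primes of $(T,2T]$ in a reduced class modulo $Wj$. Trivially $R(j)\ll T/j$. For $c=1$ we have
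\[
P_u(\chi)Q_v(\overline\chi)=Y^2/\phi(k)^2+O(TR(k)/k),
\]
and the first term gives $Y^2h_0(k)h_1(m)$. For $1<c\le T^{2\gamma}$, the orthogonality of characters and Cauchy's inequality give
\[
\frac1c\ \sideset{}{^*}\sum_{\chi\bmod c}|P_u(\chi)Q_v(\overline\chi)|\le cR(kc)^2\ll\frac{TR(kc)}k .
\]
The product $kc$ determines $k$ and $c$. These errors therefore total $O\bigl(T\sum_{j\le T^{3\gamma}}4^{\omega(j)}R(j)\bigr)$, which is acceptable by Cauchy's inequality and the Bombieri--Vinogradov theorem. Finally, if $T^{2\gamma}\le C\le T^{1-2\gamma}$, then \eqref{large} gives
\[
\sum_{C<c\le2C}\frac1c\ \sideset{}{^*}\sum_{\chi\bmod c}|P_u(\chi)Q_v(\overline\chi)|\ll\Bigl(C+\frac TC\Bigr)\frac Tk\ll\frac{T^{2-2\gamma}}k .
\]
Summing over $\Omega_k$, over $k$ and over dyadic $C$ gives $O(T^{2-\gamma/2})$. This proves \eqref{level}.

\subsection{Study of $\Sigma_1$.}\label{S1}
We apply Lemma \ref{sieve}(i) to $h_0$ with $D=T^\gamma$ and $z=T^\delta$, so that $s=1/\gamma$. We apply Lemma \ref{sieve}(ii) to $h_1$ with $D=T^{1-2\gamma}$ and $z=T^{1-3\gamma}$, so that $s\ge1+\gamma$. The hypothesis of (ii) follows from \eqref{mertens}. Let $V_0$ and $V_1$ be the two products $V(z)$. Then $Y^2V_0V_1\gg Z^2\Pi$.

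For a pair $(p,q)$, let $I_0$ and $I_1$ be the indicators of surviving the two sieves, and let $\alpha^\pm$ and $\beta^\pm$ be the sums of weights which bound them. We have
\[
I_0I_1=\alpha^+I_1-(\alpha^+-I_0)I_1\ge\alpha^+\beta^--(\alpha^+-\alpha^-)\beta^+ .
\]
Summing over the pairs and using \eqref{level}, we get
\[
\Sigma_1\ge Y^2V_0V_1\bigl(c_0\sqrt\gamma-O(\exp(-1/\gamma))-o(1)\bigr).
\]
For small $\gamma$ this is the first bound in \eqref{three}.

\subsection{Study of $\Sigma_2$.}
The part of $f(p,q)$ prime to $W$ is $O_E(T^2)$. By \eqref{parity}, for a pair counted by $\Sigma_2$ this part is $j\ell_1\ell_2$, where $\ell_1\le\ell_2$ are inert,
\[
T^{1-3\gamma}\le\ell_1\le T^{1+\gamma},\qquad j\le T^{7\gamma},
\]
and $j$ is composed of primes of $\cL^+$. Fix $j$ and $\ell_1$, and put $m=j\ell_1$. The point $(p,q)$ lies in one of the $2^{\omega(m)}$ lattices $v\equiv\nu u\pmod m$, where $\nu^2\equiv E\pmod m$.

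At a non-zero point of such a lattice, $f$ is non-zero and divisible by $m$. So this point has length $\gg_E\sqrt m$. Hence, for $(k,Wm)=1$, the number of lattice points of $(T,2T]^2$ in a given class modulo $Wk$ is
\[
\frac{T^2}{W^2k^2m}+O_E\Bigl(\frac T{\sqrt m}\Bigr).
\]
We sieve the lattice points congruent to $(a,b)$ modulo $W$ by the primes $\ell<T^{1/10}$ not dividing $j$, using Lemma \ref{sieve}(i) with $D=T^{1/10}$. We remove the points with $\ell\mid uvf(u,v)$ and, if $\ell<T^\delta$, those with $\ell\mid(u-1)(v-1)$. These conditions define at most six lines modulo $\ell$. The remainder is $O_E(T^{13/10}/\sqrt m)$, which is negligible because $m\le T^{1+8\gamma}$. The number of points left is therefore
\[
\ll\frac{Z^2\Pi}{j\ell_1}\Bigl(\frac j{\phi(j)}\Bigr)^6\prod_{\ell<T^{1/10},\ \ell\in\cL^+}\Bigl(1-\frac2\ell\Bigr).
\]
The second bound in \eqref{three} now follows from
\[
\sum_{\ell_1}\frac1{\ell_1}\ll\gamma\qquad\text{and}\qquad
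\sum_j\frac{2^{\omega(j)}}j\Bigl(\frac j{\phi(j)}\Bigr)^6\ll\prod_{\ell<T^{1/10},\ \ell\in\cL^+}\Bigl(1+\frac2\ell\Bigr).
\]

\subsection{Study of $\Sigma_3$.}\label{S3}
We use Lemma \ref{sieve}(i) again with $D=z=T^{1/10}$. For fixed $p$, the prime $q$ avoids the class $0$ modulo $\ell$, the class $1$ if $\ell<T^\delta$, and the two roots of $f(p,\cdot)$ if $\ell\in\cL^-$. At most two of these classes coincide, and only when $\ell\mid f(p,1)$. So there are $O(Z\Pi H(p))$ choices of $q$, where
\[
H(p)=\prod_{\ell\mid f(p,1)}\Bigl(1+\frac1\ell\Bigr),\qquad
H(p)^2\le\sum_{\substack{k\mid f(p,1)\\k\le\sqrt T}}\frac{3^{\omega(k)}}k+O(1),
\]
and $k$ is squarefree and prime to $W$. For such $k\le\sqrt T$, the same sieve gives
\[
\#\{p\in\cP:\ k\mid f(p,1)\}\ll\frac{2^{\omega(k)}}k\Bigl(\frac k{\phi(k)}\Bigr)^2Z .
\]
Thus $|\cP|\ll Z$ and $\sum_{p\in\cP}H(p)^2\ll Z$. By Cauchy's inequality, the pairs with $p\in\mathcal E$ contribute $O(\sqrt{c_1}Z^2\Pi)$. The same argument applies with $p$ and $q$ exchanged. This completes the proof of Lemma \ref{mainlem}.

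\section{Choice of the parameter $\rho$.}
By Lemma \ref{easy}, it is enough to prove Theorem \ref{thm1} in the following cases, where $\nu=\ord_2n$:
\begin{itemize}
\item[(a)] some prime $\ell\ge5$ divides $n$ to an odd power;
\item[(b)] $n=-2m^2$, $-3m^2$ or $6m^2$, with $m\neq0$;
\item[(c)] $n=-m^2$ or $3m^2$, with $\nu\in\{0,2,4\}$;
\item[(d)] $n=-6m^2$, with $\nu\in\{3,5,7\}$.
\end{itemize}
We assume from now on that one of them holds. In particular $n$ is not a square.

Let $B=\Q[\theta]/(\theta^3+n/2)$ and $B_\ell=B\otimes\Q_\ell$. For a ring $R$ we write $R[\sqrt d]$ for $R[\Theta]/(\Theta^2-d)$, even if $d$ is a square. We say that $\rho\in\Q_\ell$ is \emph{accessible} if $\rho-\theta$ is the product of an element of $\Q_\ell^*$ and a norm from $B_\ell[\sqrt d]$ to $B_\ell$.

\subsection{The primes dividing $6n$.}\label{badprimes}
\begin{lemma}\label{rholocal}
For each $\ell\mid6n$ there is an admissible and accessible $\rho_\ell\in\Q_\ell$, such that
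\[
\prod_{\ell\mid6n}(d,n+2\rho_\ell^3)_\ell=1 .
\]
\end{lemma}
\begin{proof}
Let $\ell\ge5$ divide $n$, and let $\rho$ be a unit. With $t=0$ we get $A\equiv-\rho/2\pmod\ell$, so $\rho$ is admissible. The element $\theta$ is topologically nilpotent, so $1-\theta/\rho$ is a square in $B_\ell$ and $\rho$ is accessible. We have $e\equiv2\rho^3\pmod \ell$. Thus $\rho=2$ gives $(d,e)_\ell=1$, and both values of the symbol occur if $\ord_\ell n$ is odd.

For $\ell=3$ we take $\rho\equiv n-1\pmod3$ with $g\ne0$, and $t=0$. Then $e\equiv1$, $g\equiv-\rho$ and $A\equiv n-1\pmod3$. So $\rho$ is admissible and $(d,e)_3=1$. Since $(\theta-n)^3\equiv0\pmod3$, the element $\theta-\rho-1$ is topologically nilpotent. Hence $\theta-\rho$ is a square and $\rho$ is accessible.

For $\ell=2$, let first $\rho$ be non-zero and $2$-adically small. With $t=1$ the number $A$ is close to $-3$, so $\rho$ is admissible. It is accessible because $\rho-\theta$ is close to $-\theta=(2/n)\theta^4$. Moreover $(d,e)_2=(-3n,n)_2=(3,n)_2$. This symbol is $1$ in case (b). In case (a) we correct the product at a prime $\ell\ge5$.

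In cases (c) and (d) write $n=2^\nu n'$. In case (c) we have $n'\equiv d/2^\nu\equiv3\pmod4$, and we choose
\[
\begin{array}{c|c|c|c|c}
\nu&\rho&t&e&g\\\hline
0&1&0&n'+2&1-4n'\\
2&\pm1&1/2&2(2n'\pm1)&1\mp16n'\\
4&2\rho',\ \rho'\in\{3,7\}&1&16(n'+\rho'^3)&16\rho'(\rho'^3-8n')
\end{array}
\]
In each row $A$ is odd. In the first row $e\equiv1\pmod4$, so $(d,e)_2=1$. In each of the other rows, the two values of $e$ have the same valuation and their odd parts differ modulo $4$. So one of them gives $(d,e)_2=1$.

In case (d) we have $n'\equiv5\pmod8$, and $d$ is twice a square. We choose
\[
\begin{array}{c|c|c|c|c}
\nu&\rho&t&e&g\\\hline
3&2&1&8(n'+2)&16(1-4n')\\
5&-2&0&16(2n'-1)&16(1+16n')\\
7&-2&0&16(8n'-1)&16(1+64n')
\end{array}
\]
Again $A$ is odd. The odd part of $e$ is $\pm1$ modulo $8$, so $(d,e)_2=1$.

It remains to see that these values are accessible. If $\nu\ne4,7$, then $B_2$ is a cubic field, and $(d,u)_{B_2}=(d,u)_2$ for $u\in\Q_2^*$. So every element of $B_2^*$ is a scalar times a norm. If $\nu=4$ or $7$, then $-n/2$ has a cube root $\theta_0\in\Q_2$ and $B_2=\Q_2\times\Q_2(\sqrt{-3})$. Scalars are norms in the second factor, so it is enough that $(d,\rho^2+\rho\theta_0+\theta_0^2)_2=1$. For $\nu=4$ we have $\theta_0/2\equiv1\pmod4$, and $(\rho^2+\rho\theta_0+\theta_0^2)/4\equiv1\pmod4$. For $\nu=7$ we have $\theta_0/4\equiv3\pmod8$, and the same quotient is $-1$ modulo $8$. The symbol is $1$ in both cases.
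\end{proof}

This is the step at which the numbers $-6m^2$ with $(m,6)=1$ are lost. For them, admissibility at $2$ forces $\ord_2\rho\ge1$, since otherwise $eA+g$ has even valuation. Then $(d,e)_2=(2,-6)_2=-1$, and we have not been able to compensate for this sign.

\subsection{Creating an everywhere admissible parameter.}
\begin{lemma}\label{rhoglobal}
Let $S_0$ be a finite set of primes containing those which divide $6n$. There are $\rho\in\Q$ and primes $s,s'\notin S_0$ such that $\rho$ is admissible at every prime and
\[
ne>0,\qquad(n/s)=-1,\qquad\ord_s\rho=-1,\qquad\ord_{s'}\rho=1 .
\]
\end{lemma}
\begin{proof}
For parameters $\sigma,u,v$ we put $h=(du^2-\sigma^2)/2$ and
\begin{gather*}
G(\Theta)=\Theta^2+\sigma\Theta+h,\qquad H(\Theta)=u\Theta+v,\\
P=h^2-dv^2-n\sigma,\qquad Q=2duv-2\sigma h+n/2 .
\end{gather*}
Expanding, we find
\begin{equation}\label{GH}
G(\Theta)^2-dH(\Theta)^2=(\Theta+2\sigma)(\Theta^3+n/2)+P-Q\Theta .
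\end{equation}
We shall take $\rho=P/Q$.

\emph{Local parameters.} Choose distinct $s,s'\notin S_0$ with $(-3/s)=(n/s)=-1$, so that $(d/s)=1$. Let $S_1$ consist of $s$, $s'$ and the primes dividing $6n$. We complete the numbers $\rho_\ell$ of Lemma \ref{rholocal} by $\rho_s=1/s$ and $\rho_{s'}=s'$. These are accessible, because $1-s\theta$ is a square in $B_s$ and $1-s'/\theta$ is a square in $B_{s'}$. Both give $(d,e)_\ell=1$.

For $\ell\in S_1$, let $\Xi\in B_\ell[\sqrt d]$ have norm proportional to $\rho_\ell-\theta$. We may assume that the coefficient of $\theta^2$ in $\Xi$ is invertible in $\Q_\ell[\sqrt d]$. Indeed we may multiply $\Xi$ by any $\Q_\ell$-point of the torus of elements of norm $1$, and these points are Zariski dense. Over an algebraic closure this torus has coordinates $\tau_1,\tau_2,\tau_3$, and the coefficient in question and its conjugate are non-zero linear forms in the $\tau_i$ and in the $\tau_i^{-1}$ respectively.

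After division by that coefficient, $\Xi=G(\theta)+H(\theta)\sqrt d$ with $G$ monic of degree $2$ and $\deg H\le1$. The norm of $\Xi$ has no term in $\theta^2$, which means that $2h=du^2-\sigma^2$. By \eqref{GH} we have found $(\sigma_\ell,u_\ell,v_\ell)\in\Q_\ell^3$ with $Q\ne0$ and $P/Q=\rho_\ell$.

\emph{Global parameters.} We take $\sigma,u,v\in\Q$ integral outside $S_1$ and close to $\sigma_\ell,u_\ell,v_\ell$ for all $\ell\in S_1$. If they are close enough, $\rho$ is admissible at the primes dividing $6n$, it has the required valuations at $s$ and $s'$, and
\begin{equation}\label{product}
\prod_{\ell\in S_1}(d,e)_\ell=1 .
\end{equation}
First we fix $u\ne0$. Next we fix $\sigma$, divisible by every $\ell\notin S_1$ which divides $u$, and so large that the resultant $R$ of $G$ and $\Theta^3+n/2$ is not zero. At these primes $Q\equiv n/2$ and $G\equiv\Theta^2$, so they divide neither $Q$ nor $R$. For each $\ell\notin S_1$ dividing $R$, we fix $v$ modulo $\ell$ so that $\ell\nmid Q$ and so that $G$ and $H$ have no common root modulo $\ell$. This excludes at most three classes, and $\ell\ge5$.

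All the conditions on $v$ hold along an arithmetic progression whose difference is composed of primes which lie in $S_1$ or divide $R$. Write $Q=Q'\prod_{\ell\in S_1}\ell^{\ord_\ell Q}$. If the difference is sufficiently divisible by the primes of $S_1$, then $Q'$ runs through a progression of integers which are prime to its difference. By Dirichlet's theorem we may take for $Q'$ an arbitrarily large prime $\ell_0$. Then $Q>0$ and $P\sim3nv^2$. So $\rho$ is large and has the sign of $n$, which gives $ne>0$.

\emph{The primes $\ell\nmid6n$ with $\ord_\ell e\ne0$.} We first show that $(d/\ell)=1$. This is known for $\ell=s$. Taking norms to $\Q$ in \eqref{GH} at $\Theta=\theta$, we see that $Q^3e/2$ is a norm from $\Q[\sqrt d]$. Hilbert reciprocity and \eqref{product} give
\[
(d/\ell_0)=\prod_{\ell\in S_1}(d,Q)_\ell=\prod_{\ell\in S_1}(d,2)_\ell\,(d,e)_\ell=1 .
\]
At any other such $\ell$, the number $\rho$ is integral and is a root of $\Theta^3+n/2$ modulo $\ell$. Then $G(\rho)^2\equiv dH(\rho)^2$ by \eqref{GH}. By construction $G(\rho)$ and $H(\rho)$ are not both divisible by $\ell$, so again $(d/\ell)=1$.

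Now either $\ord_\ell\rho<0$ and $g=\rho^4(1-4n/\rho^3)$, or $\rho$ is a unit and $g\equiv9\rho^4\pmod\ell$. In both cases $g$ is a square in $\Q_\ell$ and $\ord_\ell e>\ord_\ell g$. Hence $(eA+g)/d$ is a square for every $A\in\Z_\ell$, and $\rho$ is admissible.

\emph{The primes $\ell\nmid6n$ with $\ord_\ell e=0$.} Here $\rho\in\Z_\ell$, and $A$ takes $(\ell+1)/2$ values modulo $\ell$ as $t$ runs over $\Z_\ell$. The polynomial $A(4n-A^3)$ has at most four roots modulo $\ell$, and only two if $\ell=5$. So $\rho$ is admissible, unless perhaps $\ell=7$ and the four values are the four roots. In that case their sum $-4g/e$ is $0$ modulo $7$. Then $e\equiv n$ or $9n$, and for $t=1$ the number $-3A\equiv9n/e$ is a non-zero square modulo $7$. So $\rho$ is admissible in this case too.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}.}

\subsection{Reducing to a norm equation in a fixed field.}
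Let $\rho$ be given by Lemma \ref{rhoglobal}. Since $\ord_se=-3$, the field $K=\Q(\sqrt{ne})$ is real quadratic. We write $N$ for its norm, $K_\ell=K\otimes\Q_\ell$, and
\[
\kappa(\lambda)=3eg(\lambda^2-e).
\]
Suppose that $\lambda\kappa(\lambda)\ne0$ and that $\xi$ has norm $\kappa(\lambda)$. We define $U$ and $t$ by
\[
\xi=eU+3\lambda t\sqrt{ne},
\]
and $A,\pi_0,\pi_1$ by \eqref{At}. The norm condition is \eqref{pell}, which is equivalent to
\begin{equation}\label{legendre}
U^2+3A\lambda^2=-3g .
\end{equation}
We define $X$ and $w$ by the formal product
\begin{equation}\label{Xw}
X+w\sqrt{-3A}=\frac{(\pi_0+\pi_1\sqrt{-3A})(U+\lambda\sqrt{-3A})}{3\rho g}.
\end{equation}
By Lemma \ref{identity} they satisfy \eqref{conic}. So $x=X/2$, $y=(A+w)/2$, $z=(A-w)/2$ is a solution of \eqref{main}. For $\lambda\in\Q_\ell$, we say that $\xi\in K_\ell$ is \emph{good at $\ell$} if $N\xi=\kappa(\lambda)$ and $x,y,z\in\Z_\ell$. We have to find $\lambda\in\Q$ and $\xi\in K$ such that $\xi$ is good at every prime. Changing $\xi$ into $-\xi$ only changes the sign of $w$, so $-\xi$ is good whenever $\xi$ is.

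\begin{lemma}\label{good}
\textup{(i)} For every $\ell$ there are a non-empty open set $\Lambda_\ell\subset\Q_\ell^*$, and a compact open subgroup $\Gamma_\ell$ of the group of elements of norm $1$ in $K_\ell$, such that each $\lambda\in\Lambda_\ell$ admits a coset $\xi\Gamma_\ell$ of good elements.

Suppose now that $6n$, $\rho$, $e$ and $g$ are units at $\ell$.

\textup{(ii)} If $\ord_\ell\lambda=0$, every integer of $K_\ell$ of norm $\kappa(\lambda)$ is good.

\textup{(iii)} Suppose that $\ord_\ell\lambda=1$ and $(-3g/\ell)=1$, or that $\ord_\ell\lambda=-1$, $\ell\equiv2\pmod3$ and $(d/\ell)=1$. Then there is $\xi$ such that $\xi\tau$ is good for all $\tau\equiv1\pmod\ell$ of norm $1$.
\end{lemma}
\begin{proof}
(i) As $\rho$ is admissible, there is $t$ with $A\in\cA_\ell$. After a small change of $t$ we have $A(4n-A^3)\ne0$. Lemma \ref{local} provides $(X,w)$, and \eqref{Xw} then determines a point $(U,\lambda_0)$ of the smooth conic \eqref{legendre}. Moving slightly along this conic, we may assume that $\lambda_0\kappa(\lambda_0)\ne0$. This gives a good $\xi_0$. For $\lambda$ near $\lambda_0$ we have $\kappa(\lambda)=\mu^2\kappa(\lambda_0)$ with $\mu$ near $1$. By continuity, $\mu\xi_0\tau$ is good when $\lambda$ is near $\lambda_0$ and $\tau$ is near $1$.

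(ii) In this case $U$, $t$ and $A$ lie in $\Z_\ell$.

(iii) If $\ord_\ell\lambda=1$, we take $t=0$. The equation $U^2=3g(\lambda^2-e)/e$ is soluble, as its right side is $-3g$ modulo $\ell$. Since $\xi\tau\equiv\xi\pmod\ell$, the numbers $U$ and $t$ attached to $\xi\tau$ are in $\Z_\ell$.

If $\ord_\ell\lambda=-1$, put $\lambda'=\ell\lambda$ and $U'=\ell U$. Let $A_0^3\equiv4n\pmod\ell$. Then
\[
eA_0+g\equiv(\rho^2+\rho A_0-A_0^2/2)^2,\qquad-3A_0\equiv d\,(2/A_0)^2\pmod\ell .
\]
So there is $t\in\Z_\ell$ with $A\equiv A_0$, and $\Z_\ell[\sqrt{-3A}]\simeq\Z_\ell\times\Z_\ell$. Equation \eqref{legendre} reads $U'^2=-3A\lambda'^2-3g\ell^2$, and has two solutions $\pm U'$. By Lemma \ref{identity}, $\pi_0+\pi_1\sqrt{-3A}$ is divisible by $\ell$ in one of the two factors. We choose the sign of $U'$ so that $U'+\lambda'\sqrt{-3A}$ is divisible by $\ell$ in the other. Their product is then divisible by $\ell$, so $\xi$ is good. This divisibility depends only on $U'$ and $t$ modulo $\ell$, that is, on $\ell\xi$ modulo $\ell$.
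\end{proof}

\subsection{Choosing two arithmetic progressions.}\label{progressions}
With the constants of Lemma \ref{mainlem}, fix an integer
\begin{equation}\label{L}
L\ge7C_1/(c_1\delta^2).
\end{equation}
We apply Lemma \ref{rhoglobal} $L$ times, and attach an index $i$ to the objects obtained at the $i$-th step. At each step we include in $S_0$ the primes at which an earlier $e_j$ or $g_j$ is not a unit. The valuations of $(e_i,g_i)$ are $(-3,-4)$ at $s_i$ and $(0,1)$ at $s_i'$. Hence the $2L$ numbers $ne_i$ and $-3g_i$ are independent modulo the group generated by the squares, by $-1$ and by the primes dividing $6n$. In particular the compositum of the $K_i$ has degree $2^L$.

Let $S$ be the set of primes at which one of the numbers $30n,\rho_i,e_i,g_i$ is not a unit. We now prescribe $\ell$-adic units $a_\ell$ and $b_\ell$ at finitely many primes $\ell$. The primes $p$ and $q$ will be close to $a_\ell$ and $b_\ell$. For odd $\ell$ we shall always have
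\begin{equation}\label{notone}
a_\ell\not\equiv1,\qquad b_\ell\not\equiv1\pmod\ell .
\end{equation}

\emph{The primes of $S$.} We choose $a_\ell,b_\ell$ for $\ell\in S$ so that all primes $p,q\notin S$ close to them satisfy, for every $i$,
\begin{equation}\label{pq}
\begin{gathered}
p\equiv2\pmod3,\qquad p\not\equiv1\pmod8,\qquad(d/p)=(ne_i/p)=1,\\
q\equiv11\pmod{12},\qquad(-3g_i/q)=(ne_i/q)=1 .
\end{gathered}
\end{equation}
By quadratic reciprocity, this amounts to choosing two characters of the group of $S$-units modulo squares. The conditions $(-3/p)=-1$ and $(d/p)=1$ are compatible because $n$ is not a square. They do not force $p\equiv1\pmod8$, because $-3$ and $d$ cannot generate both $-1$ and $2$ modulo squares. The conditions involving $e_i$ and $g_i$ are independent of the others. For $\ell\ge5$ only the quadratic characters of $a_\ell$ and $b_\ell$ matter, so \eqref{notone} can be met.

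\emph{Two primes for each $i$.} We choose $\lambda_i\in\Q$ with $\lambda_ib_\ell/a_\ell\in\Lambda_{i,\ell}$ for all $\ell\in S$. We take it of the form $\mu_iq_i/p_i$, where $\mu_i$ is an $S$-unit and $p_i,q_i$ are primes with
\[
p_i\equiv2\pmod3,\qquad(d/p_i)=1,\qquad(-3g_i/q_i)=1 .
\]
Once $\mu_i$ has suitable valuations, the requirement at $S$ is a congruence on $q_i/p_i$, which may be taken to determine $(-3g_i/p_i)(-3g_i/q_i)$. By independence we are free to prescribe $(-3g_i/p_i)$, so Dirichlet's theorem provides $p_i$ and then $q_i$. We take these $2L$ primes distinct, outside $S$, and larger than $2L+5$. For $\ell=p_j$ and $\ell=q_j$, we choose $a_\ell,b_\ell$ satisfying \eqref{notone} so that $\kappa_i(\lambda_ib_\ell/a_\ell)$ is a unit for all $i\ne j$. This excludes fewer than $2L$ values of $b_\ell/a_\ell$ modulo $\ell$. We put $E_i=e_i/\lambda_i^2$. These numbers are distinct, as they lie in different square classes.

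\emph{Primes which represent the ideal classes.} Fix $i$, and omit it from the notation for $K$ and the associated groups. For $\ell\in S$, let $\Gamma_\ell$ be as in Lemma \ref{good}(i). For $\ell=p_i,q_i$, let it be the group of $\tau\equiv1\pmod\ell$ of norm $1$. For all other $\ell$, let it be the group of all units of norm $1$. On the id\`ele group $J$ of $K$, consider the character
\[
\psi(\zeta)=\prod_v(n,N\zeta_v)_v,
\]
where $v$ runs over all places of $\Q$. It is trivial on $K^*$. Let $J_0$ be the open subgroup of those $\zeta$ for which $\psi(\zeta)=1$ and $\zeta_\ell/\overline\zeta_\ell\in\Gamma_\ell$ for all $\ell$. The group $J/K^*J_0$ is finite.

For a prime ideal $\fr$, let $\varpi_\fr$ be an id\`ele which is a uniformizer at $\fr$ and is $1$ elsewhere. By the theorem on primes in ray classes, every class of $J/K^*J_0$ contains $\varpi_\fr$ for infinitely many $\fr$ of degree one. We choose one such $\fr$ in each class on which $\psi=1$, and an additional one, $\fr_0$, in the trivial class. Let $\mathcal R_i$ be the set of rational primes $r$ below them. We take all these primes, for all $i$, distinct, larger than the primes used before, and prime to the differences $E_j-E_k$ with $j\ne k$.

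Each $r\in\mathcal R_i$ splits in $K$, and $(n/r)=\psi(\varpi_\fr)=1$. So $(e_i/r)=1$, and we can choose $b_r/a_r$ with
\begin{equation}\label{once}
\ord_r\kappa_i(\lambda_ib_r/a_r)=1 .
\end{equation}
Then $\kappa_j(\lambda_jb_r/a_r)$ is a unit for $j\ne i$. Since $r\ge7$, we can meet \eqref{notone} and still prescribe $(a_r/r)$.

We use this freedom at the prime $r_0$ below $\fr_0$. Write $\varpi_{\fr_0}\in\alpha_0J_0$ with $\alpha_0\in K^*$, and put $\eta_i=\alpha_0/\overline\alpha_0$. Then $\eta_i\in\Gamma_\ell$ for $\ell\ne r_0$, and $(\eta_i)=\fr_0/\overline\fr_0$. Therefore $N\alpha_0$ has odd valuation at $r_0$, and even valuation at every other prime outside $S$. We choose $a_{r_0}$ so that $(N\alpha_0/p)=-1$ for the large primes $p$ under consideration. As $\eta_i=\alpha_0^2/N\alpha_0$, it follows that
\begin{equation}\label{eta}
\eta_i\ \text{ is not a square modulo the primes of $K_i$ above $p$.}
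\end{equation}
Finally, let $\ep_i\ne\pm1$ be a unit of $K_i$ which lies in every $\Gamma_\ell$. A suitable power of the fundamental unit has this property.

Let $W$ be a product of sufficiently high powers of all the primes at which $a_\ell$ and $b_\ell$ have been prescribed. Let $a$ and $b$ be the corresponding classes modulo $W$.

\subsection{Finding a pair of non-exceptional primes.}
Let $p\equiv a$ and $q\equiv b\pmod W$ be large primes, and let $\lambda=\lambda_iq/p$. At each $\ell\mid W$, the number $\kappa_i(\lambda)$ is a local norm from $K_i$. At $p_i$, $q_i$ and the primes of $S$ this follows from Lemma \ref{good}. The primes of $\mathcal R_i$ split in $K_i$, and at the remaining ones $K_i$ is unramified and $\kappa_i(\lambda)$ is a unit. The places $p$, $q$ and $\infty$ split in $K_i$. For $\ell\nmid Wpq$ we have
\[
\ord_\ell\kappa_i(\lambda)=\ord_\ell(q^2-E_ip^2).
\]
By Hilbert reciprocity, \eqref{parity} holds with $E=E_i$ and $\Delta=ne_i$. These two numbers are units outside $W$, and none of $e_i$, $ne_i$, $n$ is a square. So Lemma \ref{mainlem} applies for every $i$ when $T$ is large.

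The sets $\cP$ and $\cQ$ do not depend on $i$. Let $\mathcal E_i$ be the set of primes in $\cP\cup\cQ$ which are exceptional for $\ep_i$. By Lemma \ref{artin},
\[
\sum_{i=1}^L|\mathcal E_i|\le6\delta^{-2}C_1Z+O(T^{1-\delta/2})\le7\delta^{-2}C_1Z .
\]
By \eqref{L}, there is an index $i$ with $|\mathcal E_i|\le c_1Z$. We fix it, and take the primes $p,q$ given by Lemma \ref{mainlem} with $\mathcal E=\mathcal E_i$.

Let $m_p$ and $m_q$ be the odd parts of $p-1$ and $q-1$. By \eqref{notone}, all their prime factors are at least $T^\delta$. Hence $(m_p,m_q)=1$. Since $p$ and $q$ are not exceptional, and $8$ divides neither $p-1$ nor $q-1$,
\begin{equation}\label{order}
\ep_i^4\ \text{ has order $m_p$ modulo $p$ and order $m_q$ modulo $q$.}
\end{equation}

\subsection{Finding an integral solution.}\label{finish}
We keep $\lambda=\lambda_iq/p$, and omit the index $i$ where we can. For each $\ell$ we choose $\xi_\ell\in K_\ell$ of norm $\kappa(\lambda)$ as follows.
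\begin{itemize}
\item For $\ell\in S$ we use Lemma \ref{good}(i).
\item For $\ell\in\{p_i,q_i,p,q\}$ we use Lemma \ref{good}(iii). It applies to $p$ and $q$ by \eqref{pq}.
\item For every other $\ell$ we take an integer of $K_\ell$. This is possible because $\kappa(\lambda)\in\Z_\ell$, and $\kappa(\lambda)$ is a unit when $\ell$ is inert. For $r\in\mathcal R_i$, in view of \eqref{once}, we take $\xi_r$ of valuation $0$ at $\fr$ and $1$ at $\overline\fr$.
\end{itemize}
For $\ell\ne p,q$, the coset $\xi_\ell\Gamma_\ell$ consists of good elements.

By the Hasse norm theorem, some $\xi_0\in K$ has norm $\kappa(\lambda)$. By Hilbert's Theorem 90, there is an id\`ele $\zeta$ with $\xi_\ell/\xi_0=\zeta_\ell/\overline\zeta_\ell$ for all $\ell$. At the prime $s\in S$ of Lemma \ref{rhoglobal}, we may replace $\xi_s$ by $-\xi_s$ and $\zeta_s$ by $\zeta_s\sqrt{ne}$. This multiplies $\psi(\zeta)$ by $(n,-ne)_s=-1$. We may therefore assume that $\psi(\zeta)=1$.

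One of the chosen ideals $\fr\ne\fr_0$ now satisfies $\zeta\varpi_\fr\in\alpha J_0$ with $\alpha\in K^*$. We replace $\xi_r$ by $\xi_r\varpi_\fr/\overline\varpi_\fr$, which is still an integer of $K_r$. Then
\[
\xi=\xi_0\,\alpha/\overline\alpha
\]
lies in $\xi_\ell\Gamma_\ell$ for every $\ell$. Thus $\xi$ is good at all primes other than $p$ and $q$, and $\xi/\xi_p$ and $\xi/\xi_q$ are units of norm $1$. The same is true of $\xi\eta$, which is still integral at $r_0$.

As $p$ splits in $K$, the units of norm $1$ modulo $p$ form a cyclic group of order $p-1$, and similarly for $q$. By \eqref{eta}, after replacing $\xi$ by $\xi\eta$ if necessary, $\xi/\xi_p$ is a square in this group. Since $p\not\equiv1\pmod8$, one of $\pm\xi/\xi_p$ has odd order modulo $p$. Since $q\equiv3\pmod4$, one of $\pm\xi/\xi_q$ has odd order modulo $q$. By \eqref{order} and the Chinese remainder theorem, there is an integer $k$ with
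\[
\ep^{4k}\xi/\xi_p\equiv\pm1\pmod p,\qquad\ep^{4k}\xi/\xi_q\equiv\pm1\pmod q .
\]
By Lemma \ref{good}(iii), $\ep^{4k}\xi$ is good at $p$ and $q$. It is good at all other primes because $\ep\in\Gamma_\ell$. The rational numbers $x,y,z$ attached to it are therefore integers, and Theorem \ref{thm1} is proved.

If $n$ is not covered by Theorem \ref{thm1}, then $-n$ is positive. So $-n=x^2+y^3+z^3$, and $n=-x^2+(-y)^3+(-z)^3$. This proves Theorem \ref{thm2}.

\end{document}
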